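\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Sharp boundary estimates for optimal transport]{Sharp boundary estimates for optimal transport maps on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

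\begin{abstract}
We determine how far an optimal transport map between arbitrary bounded convex domains can be from Lipschitz. For positive square-Dini densities its modulus of continuity is at most $r\exp(C\sqrt{\log(1/r)})$. For Dini densities its derivative is at most $\exp(C\sqrt{\log(1/d)})$ at distance $d$ from the boundary. Both bounds are optimal in every dimension $n\geq3$, already for uniform densities. For uniform densities in the plane, the optimal bound on the derivative is $C\log^3(1/d)$. We also obtain global Sobolev estimates for discontinuous densities. The main tool is a monotonicity formula which contains no second derivatives of the potential, and whose error is quadratic in the oscillation of the densities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega,\Omega'\subset\R^n$ be bounded open convex sets carrying densities $g,g'$ of equal mass. By Brenier's theorem \cite{Brenier}, the optimal transport map for the quadratic cost is the gradient of a convex function $u$, which solves
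\begin{equation}\label{eq:OT}
\det D^2u=\frac{g(x)}{g'(\nabla u(x))}\quad\text{in }\Omega,\qquad \nabla u(\Omega)=\Omega'.
\end{equation}
This paper concerns the behaviour of $u$ near $\del\Omega$ when nothing beyond convexity is assumed of the domains. Throughout, $g,g'$ are Borel functions on the closed domains, and $K\geq1$ is a constant such that
\begin{equation}\label{eq:K}
K^{-1}\leq g,g'\leq K,\qquad \Omega,\Omega'\subset B_K(0),\qquad \Omega,\Omega'\text{ contain balls of radius }K^{-1}.
\end{equation}

Caffarelli \cite{Caf1,Caf2} showed that \eqref{eq:K} implies $u\in C^{1,\gamma}(\overline\Omega)$ for a small $\gamma>0$. For sufficiently regular boundaries and densities, $C^{2,\alpha}$ estimates are due to Delano\"e \cite{Del}, Caffarelli \cite{Caf3}, Urbas \cite{Urbas}, Chen-Liu-Wang \cite{CLW} and Collins-Tong \cite{CT}. On general convex domains the best known regularity is $u\in C^{1,1-\eps}(\overline\Omega)\cap W^{2,p}(\Omega)$ for all $\eps>0$ and $p<\infty$. It was proved
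\begin{itemize}
\item by Savin-Yu \cite{SY}, for $n=2$ and uniform densities;
\item by Collins-Tong \cite[Theorem 1.1]{CT}, for all $n$ and Dini continuous densities;
\item by Chen-Li-Wang \cite{CLiW}, for all $n$ and continuous densities.
\end{itemize}
The potential need not be $C^{1,1}$, and Collins-Firester-Tong \cite{CFT} recently gave criteria, in terms of tangent cones, for $C^{1,1}$ regularity to hold or fail at a point. The arguments of \cite{CT,CLiW} rely on blow-up and compactness, and do not say how large the failure can be. We answer this question.

Set $d(x)=\min\{1,\dist(x,\del\Omega)\}$ and
\[
\theta(r)=\sup_{|x-z|\leq r}|g(x)-g(z)|+\sup_{|y-w|\leq r}|g'(y)-g'(w)|,\qquad
\Theta(r)=\int_r^1\frac{\theta(\rho)^2}{\rho}\,d\rho .
\]
We do not assume that $\theta(0+)=0$.

\begin{theorem}\label{thm:modulus}
Assume \eqref{eq:OT} and \eqref{eq:K}. There is $C=C(n,K)$ such that for all $x,z\in\overline\Omega$ with $0<r=|x-z|\leq1$,
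\[
|\nabla u(x)-\nabla u(z)|\leq r\exp\Big(C\sqrt{(1+\Theta(r))\log(e/r)}\Big).
\]
In particular, if $\int_0^1\theta(\rho)^2\rho^{-1}d\rho<\infty$, then $\nabla u$ has modulus of continuity $r\exp(C'\sqrt{\log(e/r)})$.
\end{theorem}

For continuous densities $\Theta(r)=o(\log(1/r))$, and we recover $C^{1,1-\eps}$ regularity with an explicit rate. In general, the theorem gives $u\in C^{1,\alpha}(\overline\Omega)$ for every $0<\alpha<1-C\theta(0+)$. For second derivatives we prove the following.

\begin{theorem}\label{thm:hessian}
Assume \eqref{eq:OT} and \eqref{eq:K}.
\begin{enumerate}
\item[(i)] If $g,g'$ are Dini continuous, there are $C,c>0$ depending only on $n,K,\theta$ such that
\[
|D^2u(x)|\leq\exp\Big(C\sqrt{\log(e/d(x))}\Big),\qquad \int_\Omega\exp\big(c\log^2(1+|D^2u|)\big)\,dx\leq C.
\]
\item[(ii)] For every $p<\infty$ there is $\delta=\delta(n,K,p)>0$ such that $u\in W^{2,p}(\Omega)$ if $\theta(0+)<\delta$.
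\item[(iii)] With no further assumption, $u\in W^{2,1+\eps}(\Omega)$ for some $\eps=\eps(n,K)>0$.
\end{enumerate}
\end{theorem}

Part (i) has the same hypotheses as \cite[Theorem 1.1]{CT}, and part (ii) contains the main theorem of \cite{CLiW}. Part (iii) is a short addendum; see \cite{CLW2} for earlier global estimates of this type.

One might expect the true loss to be a power of $\log(1/r)$. It is not.

\begin{theorem}\label{thm:sharp}
Let $n\geq3$ and $g=g'=1$. There are $K=K(n)$ and $c>0$ with the following property. For every positive function $\eta$ with $\eta(r)\to0$ as $r\to0$, there are convex domains satisfying \eqref{eq:K}, with $\Omega'$ a rectangular box, and points $x_0\in\del\Omega$ and $x_j,z_j\in\Omega$, such that $r_j=|x_j-x_0|\to0$, $d_j=d(z_j)\to0$, and
\[
|\nabla u(x_j)-\nabla u(x_0)|\geq r_j\,e^{\eta(r_j)\sqrt{\log(1/r_j)}},\qquad |D^2u(z_j)|\geq e^{\eta(d_j)\sqrt{\log(1/d_j)}}.
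\]
If the domains are allowed to depend on $j$, the same holds with $\eta\equiv c$.
\end{theorem}

The restriction $n\geq3$ is necessary, as the following sharpening of \cite{SY} shows.

\begin{theorem}\label{thm:plane}
Let $n=2$ and $g=g'=1$, and assume \eqref{eq:OT} and \eqref{eq:K}. There is $C=C(K)$ such that
\[
|D^2u(x)|\leq C\log^3\frac{e}{d(x)},
\]
and $\nabla u$ has modulus of continuity $Cr\log^3(e/r)$. The exponent $3$ in the Hessian bound cannot be lowered with a constant depending only on $K$, even if $\Omega$ is a square and $\Omega'$ is a triangle.
\end{theorem}

We do not determine the optimal bound for non-constant Dini densities in the plane. There, Theorem~\ref{thm:hessian}(i) is the best we prove.

The idea of controlling boundary regularity by a monotone volume ratio is due to Collins-Tong \cite{CT}. We use a different quantity, the product $s^{-n}\int_\Omega e^{-u/s}\int_{\Omega'}e^{-v/s}$, where $v$ is the Legendre transform of $u$. For homogeneous functions on cones this is the Mahler type volume studied variationally in \cite{CFT}. For a general solution, we show that its derivative in $t=\log(1/s)$ is governed by the relative entropy between the two measures $e^{-u/s}dx$ and $e^{-v/s}dy$. The resulting deficit $\D(t)$ is integrable, and the sections of $u$ change shape at speed at most $C\sqrt{\D(t)}$. The bound $C\sqrt t$ then comes from the Cauchy-Schwarz inequality. Unlike in \cite{CT,CLiW}, no approximation or blow-up is needed.

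Section~\ref{sec:prelim} collects known results. The monotonicity formula is proved in Section~\ref{sec:mono}, and Theorems~\ref{thm:modulus} and~\ref{thm:hessian} in Section~\ref{sec:global}. Section~\ref{sec:sharp} contains the examples of Theorem~\ref{thm:sharp}. Section~\ref{sec:plane} treats the plane by complex analysis.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$ and $K$. Matrices carry the operator norm.

\subsection{Potentials and sections}
Define $v(y)=\sup_{x\in\Omega}(x\cdot y-u(x))$ on $\R^n$, and extend $u$ to $\R^n$ by $u(x)=\sup_{y\in\Omega'}(x\cdot y-v(y))$. We use Caffarelli's theory \cite{Caf1,Caf2} in the following form; see also \cite[Theorem 1.1]{JS} and \cite[Proposition 2.1]{CLiW}.

\begin{prop}\label{prop:caf}
There is $\gamma=\gamma(n,K)\in(0,1)$ such that $\nabla u$ and $\nabla v$ have $C^{\gamma}$ norm at most $C$ on $B_{K+1}(0)$. They restrict to mutually inverse homeomorphisms between $\overline\Omega$ and $\overline{\Omega'}$, and $u$ is an Alexandrov solution of \eqref{eq:OT}.
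\end{prop}

Given $x_0\in\overline\Omega$, to \emph{normalize at $x_0$} means to translate both domains and subtract affine functions so that $x_0=\nabla u(x_0)=0$ and $u(0)=v(0)=0$. Then $u,v\geq0$, and on the graph $\{y=\nabla u(x),\ x\in\overline\Omega\}$ we have $u(x)+v(y)=x\cdot y$. Since $v(y)\leq C|y|^{1+\gamma}$ for $|y|\leq1$, Legendre duality gives
\begin{equation}\label{eq:growth}
u(x)\geq c|x|^{1+1/\gamma}\quad\text{on }\overline\Omega .
\end{equation}
In particular $u$ is strictly convex on $\overline\Omega$. Write $S_s=\{x\in\Omega:u(x)<s\}$. The next lemma is standard.

\begin{lem}\label{lem:volume}
We have $S_{\lambda s}\subset\lambda S_s$ for $\lambda\geq1$, and $|S_s|\leq Cs^{n/2}$.
\end{lem}

\begin{proof}
The inclusion is convexity. By John's lemma there is an ellipsoid $p+A(B_1)\subset S_s$, with $A$ positive definite and $|S_s|\leq C\det A$. As $0\leq u\leq s$ on it, $|A\nabla u|\leq2s$ on $p+A(B_{1/2})$. The gradient image of the latter set thus has volume at most $Cs^n/\det A$. By \eqref{eq:K} it has volume at least $c\det A$.
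\end{proof}

\subsection{Interior estimates}
Let $B_1\subset\tilde S\subset B_n$ be convex. Let $\tilde u$ be the convex solution of $\det D^2\tilde u=f$ vanishing on $\del\tilde S$, where $K^{-2}\leq f\leq K^2$. On the set $\{\tilde u<\frac12\min\tilde u\}$ the following estimates hold.
\begin{enumerate}
\item[(I1)] If $f$ is Dini continuous, then $\tilde u$ is $C^2$, and $|D^2\tilde u|$ is bounded in terms of $n,K$ and the modulus of continuity of $f$ \cite{JW}.
\item[(I2)] If $\operatorname{osc}f\leq\delta_0(n,K,p)$, then $\|D^2\tilde u\|_{L^p}\leq C(n,K,p)$ \cite{Caf4}.
\item[(I3)] Always, $\tilde u\in W^{2,1+\eps_0}$ and $\|D^2\tilde u\|_{L^{1+\eps_0}}\leq C$, for some $\eps_0(n,K)>0$ \cite{DFS,Schmidt}.
\end{enumerate}

\subsection{The loss factor}
For $0<r\leq1$ put
\[
\Lambda(r)=\exp\sqrt{(1+\Theta(r))\log(e/r)}.
\]
This function is non-increasing and at least $e$, so constant factors can be absorbed into its powers. Since $\theta$ is non-decreasing and at most $2K$, we have $\Theta(r^k)\leq k\Theta(r)$ for $k\geq1$. It follows that
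\begin{equation}\label{eq:Lambda}
\Lambda(r)\leq(e/r)^C,\qquad \Lambda(cr^k)\leq\Lambda(r)^{C'}\quad\text{with }C'=C'(K,c,k).
\end{equation}

\section{Monotonicity formula}\label{sec:mono}

Normalize at an arbitrary $x_0\in\overline\Omega$. For $t\geq0$ put $s=e^{-t}$ and
\[
U=\frac{u(x)}s,\qquad V=\frac{v(y)}s,\qquad Z=\int_\Omega e^{-U}dx,\qquad Z'=\int_{\Omega'}e^{-V}dy.
\]
We regard $\Pp=Z^{-1}e^{-U}dx$ and $\Pp'=Z'^{-1}e^{-V}dy$ as probability measures on the graph of $\nabla u$, with expectations $\E$ and $\E'$. On the graph $U+V=x\cdot y/s$. The transport condition says that $dy=e^{\ell}dx$, where $\ell=\log g(x)-\log g'(y)$. Therefore
\begin{equation}\label{eq:L}
L:=\log\frac{d\Pp}{d\Pp'}=V-U-\ell+\log\frac{Z'}Z .
\end{equation}
The symmetrized relative entropy of the two measures is
\[
J=(\E-\E')[L]=\E\big[L(1-e^{-L})\big]\geq0 .
\]
Let $\nu$ be the outer normal of $\Omega$. Since $0\in\overline\Omega$, we have $x\cdot\nu\geq0$, so
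\[
\beta[q]=\frac1Z\int_{\del\Omega}q\,e^{-U}\,(x\cdot\nu)\,d\mathcal H^{n-1}
\]
is a positive linear functional. Write $\beta=\beta[1]$, and define $\beta'$ likewise on $\Omega'$.

\begin{lem}\label{lem:basic}
If $q(x)$ is a homogeneous polynomial of degree $k$, then
\begin{equation}\label{eq:ibp}
\E[q\,(U+V)]+\beta[q]=(n+k)\,\E[q],
\end{equation}
and the same holds on the target side. Moreover,
\begin{equation}\label{eq:basic}
e^{-1}|S_s|\leq Z\leq C|S_s|,\qquad \E[U^2]\leq C,\qquad |L-(V-U)|\leq C .
\end{equation}
\end{lem}

\begin{proof}
The identity is the divergence theorem for the $C^1$ vector field $qe^{-U}x$. The first two bounds follow from $|S_{\lambda s}|\leq\lambda^n|S_s|$. By \eqref{eq:ibp}, $\E[V]\leq n$, so Jensen's inequality gives $Z'/Z=\E[e^{U-V+\ell}]\geq K^{-2}e^{-n}$. By symmetry $|\log(Z'/Z)|\leq C$, and the last bound follows from \eqref{eq:L}.
\end{proof}

\begin{theorem}\label{thm:mono}
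Let $\M(t)=\log(s^{-n}ZZ')$, $\D(t)=\beta+\beta'+J$, and $\omega(t)^2=\frac12(\E+\E')[(\ell-\ell(0))^2]$. Then
\[
\frac{d\M}{dt}=\frac12\D+\frac12(\E-\E')[\ell]\geq\frac14\big(\D-\omega^2\big).
\]
\end{theorem}

\begin{proof}
Since $\del_tU=U$ and $\del_tV=V$, we have $\frac{d\M}{dt}=n-\E[U]-\E'[V]$. By \eqref{eq:ibp} with $q=1$,
\[
\E[U]=\frac{n-\beta}2-\frac12\E[V-U],\qquad \E'[V]=\frac{n-\beta'}2+\frac12\E'[V-U].
\]
By \eqref{eq:L}, $(\E-\E')[V-U]=J+(\E-\E')[\ell]$. This proves the identity.

Let $p,p'$ be the densities of $\Pp,\Pp'$ with respect to $dx$. From $(p-p')\log(p/p')\geq2(p-p')^2/(p+p')$ and the Cauchy-Schwarz inequality,
\[
|(\E-\E')[\ell]|=\Big|\int(\ell-\ell(0))(p-p')\Big|\leq\omega\sqrt J\leq\frac{J+\omega^2}2 .\qedhere
\]
\end{proof}

\begin{corr}\label{cor:deficit}
For all $t\geq0$, with $s=e^{-t}$,
\[
\int_0^t(\D+\omega^2)\,dt'\leq C(1+\Theta(s)),\qquad Z\geq c\,s^{n/2}e^{-C\Theta(s)}.
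\]
\end{corr}

\begin{proof}
By \eqref{eq:growth} and Proposition~\ref{prop:caf}, $|x|+|y|\leq C(x\cdot y)^{2\gamma_1}$ on the graph, for some $\gamma_1=\gamma_1(n,K)\in(0,1)$. Hence $U+V\geq cs^{-1/2}$ on the set where $|x|+|y|>s^{\gamma_1}$. By \eqref{eq:ibp} and Markov's inequality, this set has measure at most $Cs^{1/2}$ for both $\Pp$ and $\Pp'$. Off this set $|\ell-\ell(0)|\leq K\theta(s^{\gamma_1})$. Thus $\omega^2\leq C\theta(s^{\gamma_1})^2+Cs^{1/2}$, and
\[
\int_0^t\omega^2\,dt'\leq C(1+\Theta(s)).
\]
Lemmas~\ref{lem:volume} and~\ref{lem:basic} give $Z,Z'\leq Cs^{n/2}$, so $\M(t)\leq C$. Also $\M(0)\geq-C$ by \eqref{eq:K}. Integrating Theorem~\ref{thm:mono} now bounds $\int_0^t\D$, and shows that $\M(t)\geq-C(1+\Theta(s))$. The lower bound on $Z$ follows.
\end{proof}

In particular, for square-Dini densities $|S_s|$ is comparable to $s^{n/2}$ for $s\leq1$. For Dini densities this is the uniform density estimate of \cite{CT}.

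\section{Global regularity}\label{sec:global}

\subsection{The size of sections}
We keep the notation of Section~\ref{sec:mono}, and measure the size of $S_s$ by the second moment $m(t)=\E|x|^2$.

\begin{prop}\label{prop:speed}
We have $\big|\frac d{dt}\log(m/s)\big|\leq C(\sqrt{\D}+\omega)$.
\end{prop}

\begin{proof}
Let $f=|x|^2/m$, so that $\E[f]=1$. The law of $x$ under $\Pp$ is log-concave, so Borell's lemma \cite{Borell}, which states that the moments of a norm under such a law are comparable, gives $\E[f^2]\leq C(n)$. By \eqref{eq:ibp},
\begin{equation}\label{eq:f2}
\E[f^2(U+V)]+\beta[f^2]\leq C,\qquad \E[(f-1)(U+V)]=2-\beta[f]+\beta .
\end{equation}
Differentiation gives $\frac d{dt}\log m=-\E[(f-1)U]$. Write $2U=(U+V)-(V-U)$, and use \eqref{eq:L} and $\E[f-1]=0$. We obtain
\[
2\frac d{dt}\log\frac ms=\beta[f]-\beta+\E[(f-1)(\ell-\ell(0))]+\E[(f-1)L].
\]
Here $\beta[f]\leq(\beta\,\beta[f^2])^{1/2}\leq C\sqrt\beta$, and $\beta\leq\sqrt{n\beta}$ because $\beta\leq n$. The third term is at most $C\omega$ in absolute value. For the last term, \eqref{eq:basic} gives
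\[
0<\frac{L}{1-e^{-L}}\leq1+L_+\leq C+U+V .
\]
Hence, by Cauchy-Schwarz and \eqref{eq:f2},
\[
|\E[(f-1)L]|^2\leq\E\big[L(1-e^{-L})\big]\;\E\big[(f-1)^2(C+U+V)\big]\leq CJ.\qedhere
\]
\end{proof}

\begin{corr}\label{cor:sections}
Let $0<s\leq1$. If $p\in\overline\Omega$ and $u(p)\leq s$, then $|p|^2\leq s\Lambda(s)^C$. The same holds for $v$ on $\overline{\Omega'}$.
\end{corr}

\begin{proof}
By Proposition~\ref{prop:speed}, Cauchy-Schwarz and Corollary~\ref{cor:deficit},
\[
\log\frac{m(t)}s\leq C+C\Big(t\int_0^t(\D+\omega^2)\Big)^{1/2}\leq C\log\Lambda(s).
\]
The map $x\mapsto(x+p)/2$ sends $\Omega$ into itself, and $U((x+p)/2)\leq U(x)+1$. Changing variables, we get $m\geq2^{-n-2}e^{-1}\E|x+p|^2$. Thus $|p|^2\leq2\E|x+p|^2+2m\leq Cm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
Normalize at $z$, and let $y=\nabla u(x)$ and $s=r|y|$. We may assume $|y|\geq r$. We may also assume $s\leq1$, since otherwise $r\geq1/(2K)$ and the claim is trivial. Now $v(y)\leq x\cdot y\leq s$ and $s\geq r^2$, so Corollary~\ref{cor:sections} gives $|y|^2\leq r|y|\Lambda(r^2)^C$. By \eqref{eq:Lambda}, $|y|\leq r\Lambda(r)^C$.
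\end{proof}

\subsection{Second derivatives}
As in Savin \cite{Savin}, we now apply the interior estimates on sections near the boundary.

\begin{lem}\label{lem:whitney}
Normalize at $x_0\in\Omega$, and let $0<d\leq d(x_0)$. There is $h\in[cd^{1+1/\gamma},1]$ such that $B_{2\rho}\subset S_h\subset B_{d/2}$, where $\rho=d\Lambda(d)^{-C}$.
\end{lem}

\begin{proof}
Take $h=\min\{1,\min_{|x|=d/2}u\}$. Then $S_h\subset B_{d/2}$, and $h\geq cd^{1+1/\gamma}$ by \eqref{eq:growth}. Corollary~\ref{cor:sections} gives $d^2\leq h\Lambda(h)^C$. Let $r=\dist(0,\del S_h)$. Then $h\leq Cr$, and $h\leq r^2\Lambda(r)^C$ by Theorem~\ref{thm:modulus}. Both $\Lambda(h)$ and $\Lambda(r)$ are at most $\Lambda(d)^C$ by \eqref{eq:Lambda}, so $r\geq d\Lambda(d)^{-C}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hessian}]
In the setting of Lemma~\ref{lem:whitney}, choose a positive definite $A$ and a point $p_0$ with $B_1\subset A(S_h-p_0)\subset B_n$. Then $|A^{-1}|\leq d$ and $|A|\leq n/\rho$. The function
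\[
\tilde u(\xi)=(\det A)^{2/n}(u-h)(p_0+A^{-1}\xi)
\]
solves $\det D^2\tilde u=f$, where $f=e^\ell$ at the corresponding point. Moreover $|D^2u|\leq\Lambda(d)^C|D^2\tilde u|$. The interior estimates apply on the image of $S_{h/2}$, and $S_{h/2}\supset B_\rho$. By Proposition~\ref{prop:caf},
\begin{equation}\label{eq:fmod}
|f(\xi)-f(\xi')|\leq C\theta\big(Cd^\gamma|\xi-\xi'|^\gamma\big).
\end{equation}

(i) By \eqref{eq:fmod}, $f$ has a Dini modulus independent of $x_0$. Also $\Theta$ is bounded. The pointwise bound follows from (I1) with $d=d(x_0)$. It implies the integral bound, since $|\{d(x)<r\}|\leq Cr$.

For the other parts let $A_k=\{x\in\Omega:2^{-k}\leq d(x)<2^{1-k}\}$, and take $d=2^{-k}$. This set is covered by at most $Cd\rho^{-n}$ balls of radius $\rho$ centered in it. If $\|D^2\tilde u\|_{L^p}^p\leq C_p$ for each of the corresponding sections, then
\begin{equation}\label{eq:layer}
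\int_{A_k}|D^2u|^p\leq C_p\,2^{-k}\Lambda(2^{-k})^{C(p+1)}.
\end{equation}

(ii) If $\delta$ is small, then by \eqref{eq:fmod} the estimate (I2) applies for all small $d$. Hence $u\in W^{2,p}_{\rm loc}(\Omega)$, and \eqref{eq:layer} holds for large $k$. For large $k$ we also have $\Lambda(2^{-k})\leq2^{2\delta k}$. So \eqref{eq:layer} is summable once $2\delta C(p+1)<1$.

(iii) By (I3), \eqref{eq:layer} and \eqref{eq:Lambda}, $\int_{A_k}|D^2u|^{1+\eps_0}\leq C2^{Ck}$. Now put the origin at the center of a ball of radius $1/K$ in $\Omega$. For $0<\lambda<1$, the divergence theorem and Proposition~\ref{prop:caf} give
\[
\int_{\Omega\setminus\lambda\Omega}\Delta u=\int_{\del\Omega}\big(\nabla u(x)-\lambda^{n-1}\nabla u(\lambda x)\big)\cdot\nu\,d\mathcal H^{n-1}\leq C(1-\lambda)^\gamma .
\]
Since $|D^2u|\leq\Delta u$, we get $\int_{A_k}|D^2u|\leq C2^{-\gamma k}$. By H\"older's inequality, $\int_{A_k}|D^2u|^{1+\eps}$ decays geometrically in $k$ when $\eps$ is small.
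\end{proof}

\section{Sharpness in dimensions three and higher}\label{sec:sharp}

We construct a corner which keeps pushing the sections to deform, with a force that decays very slowly as they become eccentric. The total deficit is finite, so the sections cannot resist this force for long. The boundary flux used below is similar in spirit to the moment map obstructions of \cite{CFT}.

Let $\kappa:\R\to(0,\frac12)$ be smooth, with $|\kappa''|\leq\kappa'$. Put $\varphi(\tau,z)=\tau\kappa(\log(\tau/z))$ for $\tau,z>0$. This function is $1$-homogeneous, and $\varphi_{\tau\tau}=(\kappa'+\kappa'')/\tau\geq0$, so it is convex. Define
\[
\Omega=\{x\in(0,1)^3:\ x_1>\varphi(x_2,x_3),\ x_2>\varphi(x_1,x_3)\},\qquad \Omega'=(0,|\Omega|^{1/3})^3,
\]
and $g=g'=1$. The convex set $\Omega$ contains $\{x\in(0,1)^3:x_2/2<x_1<2x_2\}$. So \eqref{eq:K} holds with an absolute $K$, and the constants in this section do not depend on $\kappa$.

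Since $x\cdot\nabla u\geq0$, the origin minimizes $u$ on $\overline\Omega$. So does $\nabla v(0)$. By strict convexity $\nabla u(0)=0$, and we normalize at this point. Let
\[
\sigma(x)=\log\frac{\max\{x_1,x_2\}}{x_3}.
\]

\begin{lem}\label{lem:force}
We have $\E[\kappa'(\sigma)]\leq C\sqrt\D$ for all $t\geq0$. Consequently $\int_0^\infty(\E[\kappa'(\sigma)])^2dt\leq C$.
\end{lem}

\begin{proof}
Let $f=x_3y_3/s$, so that $0\leq f\leq U+V$. The divergence theorem for $y_3e^{-V}e_3$ on $\Omega'$ and for $x_3e^{-U}e_3$ on $\Omega$ gives
\[
\E'[f]\leq1,\qquad \E[f]=1-\frac1Z\int_{\del\Omega}x_3\nu_3e^{-U}d\mathcal H^2 .
\]
Among the flat faces of $\Omega$ only $\{x_3=1\}$ contributes. There $x_3\nu_3=x\cdot\nu$, so its contribution to $\E[f]$ is at least $-\beta$.

The curved face $\{x_1=\varphi(x_2,x_3)\}$ is a graph over $(0,1)^2$, on which
\[
-x_3\nu_3\,d\mathcal H^2=x_2\,\kappa'(\log(x_2/x_3))\,dx_2\,dx_3 .
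\]
For fixed $(x_2,x_3)$, the points of $\Omega$ with $x_1<x_2$ form a segment of length at most $x_2$ starting on this face. Along it $u$ increases, because $y_1>0$. The contribution of this face to $\E[f]$ is therefore at least $\E[\kappa'(\sigma)1_{\{x_1<x_2\}}]$. Adding the other curved face, we obtain
\[
\E[\kappa'(\sigma)]\leq\beta+(\E-\E')[f]\leq\beta+\E\big[f(1-e^{-L})1_{\{L>0\}}\big].
\]
For $L>0$ we have $(1-e^{-L})/L\leq\min\{1,1/L\}$, and $f\leq2U+L+C$ by \eqref{eq:basic}. By Cauchy-Schwarz, the square of the last expectation is at most
\[
J\,\E\big[f^2\min\{1,1/L\}1_{\{L>0\}}\big]\leq CJ\,\E[1+U^2+L_+]\leq CJ .
\]
This proves the first claim. The second follows from Corollary~\ref{cor:deficit}, as $\Theta=0$.
\end{proof}

\begin{prop}\label{prop:example}
Let $\one=(1,1,1)$. There is an absolute $N_0$ with the following property. If $N\geq N_0$, $0<a\leq1$, and $\kappa'\geq a/N$ on $[-4N,4N]$, then there is $\tau\in(0,1)$ with
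\[
u(\tau\one)\geq e^N\tau^2,\qquad \log(1/\tau)\leq CN^2/a^2 .
\]
\end{prop}

\begin{proof}
By \eqref{eq:growth}, for $t$ larger than an absolute constant $t_0$ there is a unique $\tau=\tau(t)\in(0,1)$ with $u(\tau\one)=s$. Since $u$ is Lipschitz, $\log(1/\tau)\leq t+C$.

Consider a time $t>t_0$ at which $s\leq e^N\tau^2$. The function $u$ increases in each coordinate, so $S_s$ contains $\tau\Omega$, and hence a ball of radius $c\tau$. By Lemma~\ref{lem:volume} and convexity,
\[
\operatorname{diam}S_s\leq Cs^{3/2}/\tau^2\leq Ce^N\sqrt s .
\]
Since $x/(1+U(x))\in S_s$ and $\E[U]\leq3$, we have $|x|\leq R:=Ce^N\sqrt s$ with $\Pp$-probability at least $\frac34$. By Corollary~\ref{cor:deficit}, $\Pp$ has density at most $Cs^{-3/2}$. So for a small $c$, the event that $|x|\leq R$ and $\min_ix_i\leq cs^{3/2}/R^2$ has probability at most $\frac14$. Hence $|\sigma|\leq3N+C\leq4N$ with probability at least $\frac12$, and
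\[
\E[\kappa'(\sigma)]\geq\frac a{2N}.
\]
By Lemma~\ref{lem:force}, the set of such times has measure at most $CN^2/a^2$. So $s>e^N\tau^2$ at some time $t\leq CN^2/a^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
It suffices to treat $n=3$. For larger $n$, multiply both domains by $(0,1)^{n-3}$, add $\frac12\sum_{i>3}x_i^2$ to $u$, and take all points over the center of $(0,1)^{n-3}$.

Let $N,a,\tau$ be as in Proposition~\ref{prop:example}, and put $\psi(\lambda)=u(\lambda\one)$. Since $u$ is bounded, $\tau\leq Ce^{-N/2}$. Convexity gives $\psi'(\tau)\geq e^N\tau$, while Proposition~\ref{prop:caf} gives $\psi'(c\tau^{1/\gamma})\leq\tau$. As $u$ is smooth in $\Omega$, we have $\psi''(\tau')\geq e^N-1$ for some $\tau'\in[c\tau^{1/\gamma},\tau]$. Let $x=\tau\one$ and $z=\tau'\one$, and note that $d(z)$ is comparable to $\tau'$. After increasing $N_0$, we conclude that
\begin{equation}\label{eq:examples}
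\frac{|\nabla u(x)|}{|x|},\ |D^2u(z)|\ \geq\ e^{N/2},\qquad e^{-CN^2/a^2}\leq|x|,\ d(z)\leq Ce^{-N/2}.
\end{equation}
In particular $N/2\geq ca\sqrt{\log(1/r)}$ for both $r=|x|$ and $r=d(z)$.

The function $\chi(\sigma)=1/(1+e^{-\sigma})$ satisfies $|\chi''|\leq\chi'$. Hence, for any numbers $N_j\geq N_0$,
\[
\kappa(\sigma)=\sum_{j\geq1}2^{-j-1}\chi(\sigma/N_j)
\]
is admissible. It satisfies the hypothesis of Proposition~\ref{prop:example} with $N=N_j$ and $a=a_j:=2^{-j-1}\chi'(4)$. Choose $N_j\to\infty$ so large that $\eta(r)\leq ca_j$ for all $r\leq Ce^{-N_j/2}$. Then \eqref{eq:examples} provides the points $x_j,z_j$. For the last assertion take $\kappa(\sigma)=\frac12\chi(\sigma/N)$ with $N\to\infty$, so that $a$ is an absolute constant.
\end{proof}

\section{Planar domains with uniform densities}\label{sec:plane}

In this section $n=2$ and $g=g'=1$, and $x_c$ is the center of a disc of radius $1/K$ in $\Omega$. We use Heinz's interior estimate \cite{Heinz}: for a smooth convex solution of $\det D^2u=1$ in a disc, $|D^2u|$ at the center is bounded in terms of the radius and $\operatorname{osc}u$.

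\subsection{The conformal structure}
We first recall the classical complex structure of the equation; see \cite{RS} for its recent use in optimal transport. The metric $G=u_{ij}dx^idx^j$ has area element $dx$ and Laplacian $u^{ij}\del_{ij}$. Since $(I+D^2u)^2=(2+\Delta u)D^2u$, the map $x+\nabla u(x)$ is conformal for $G$. It is a homeomorphism of $\overline\Omega$ onto a closed Jordan domain. The theorems of Riemann and Carath\'eodory therefore identify $\overline\Omega$ with the closed unit disc, with $x_c$ at the center. Let $d_{\rm hyp}$ be the hyperbolic distance.

A direct computation gives
\[
|dx_1+i\,du_2|^2=u_{22}\,G,\qquad d(u_1+ix_2)=w\,d(x_1+iu_2),\qquad w:=\frac{1-iu_{12}}{u_{22}} .
\]
So $x_1+iu_2$ is a holomorphic coordinate, and $u_1+ix_2$ and $w$ are holomorphic. Writing $w=re^{-i\phi}$ with $|\phi|<\pi/2$, we have
\begin{equation}\label{eq:hess}
D^2u=\frac1{\cos\phi}\begin{pmatrix}r&\sin\phi\\ \sin\phi&1/r\end{pmatrix}.
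\end{equation}

\begin{lem}\label{lem:hyp}
For $x\in\Omega$ we have $\log(1/d(x))-C\leq d_{\rm hyp}(x,x_c)\leq C\log(e/d(x))$.
\end{lem}

\begin{proof}
Recall that $d_{\rm hyp}(p,q)=\sup\log(f(p)/f(q))$, where $f$ ranges over positive harmonic functions. Taking for $f$ the distance to a supporting line of $\Omega$ gives the lower bound.

For the upper bound normalize at $x$, and take $h$ from Lemma~\ref{lem:whitney} with $d=d(x)$. Consider the sections $S^j=S_{2^jh}$, up to the first index $j_1\leq C\log(e/d(x))$ at which $S^{j_1}=\Omega$. Their areas are comparable to $2^jh$, by Lemma~\ref{lem:volume} and Corollary~\ref{cor:deficit}. Let $p_j$ be the center of the John ellipse of $S^j$.

Divide $u$ by $2^jh$, and apply a linear map of determinant $(2^jh)^{-1}$ which makes the John ellipse of $S^{j+1}$ round. We get a solution of the same equation with values in $[0,2]$, on a convex set with inner and outer radii comparable to $1$. The image of $S^j$ has area at least $c$, so the segment from $p_j$ to $p_{j+1}$ stays at distance at least $c$ from the boundary. By Heinz's estimate the Laplacian is uniformly elliptic near this segment. Harnack's inequality gives $d_{\rm hyp}(p_j,p_{j+1})\leq C$.

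The same argument bounds $d_{\rm hyp}(p_{j_1},x_c)$. It also bounds $d_{\rm hyp}(x,p_0)$, because Alexandrov's estimate keeps the minimum point $x$ away from the boundary of the normalized section $S^0$. Summing over $j$ proves the lemma.
\end{proof}

\subsection{The upper bound}
By stability of optimal maps and interior estimates, we may assume that $\Omega,\Omega'$ are smooth and uniformly convex. Then $u\in C^\infty(\overline\Omega)$ by \cite{Del,Caf3,Urbas}.

Fix $x_*\in\Omega$ and put $T=\log(e/d(x_*))$. Rotate both domains so that $D^2u(x_*)=\operatorname{diag}(\lambda,1/\lambda)$ with $\lambda\geq1$. Then $|w(x_*)|=\lambda$, and we must show that $\lambda\leq CT^3$. Let $\lambda_0=\lambda_0(K)$ be large; in particular $\lambda_0>|w(x_c)|$ by Heinz's estimate. We may assume $\lambda>\lambda_0$.

\medskip
\noindent{\bf Step 1: the boundary condition.}
Let $a$ and $a'$ be the angles of the counterclockwise tangents to $\del\Omega$ at $x$ and to $\del\Omega'$ at $\nabla u(x)$. We lift them continuously to the universal cover of $\del\Omega$. Both are strictly increasing. Since $D^2u$ maps the first tangent to a positive multiple of the second, we can arrange that $|a-a'|<\pi/2$.

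Discard the four boundary points where $a+a'\in\frac\pi2+\pi\mathbb Z$. At the others let $m$ be the integer nearest to $(a+a')/\pi$, which is non-decreasing along the boundary. The angles $\alpha=a-m\pi/2$ and $\alpha'=a'-m\pi/2$ satisfy $|\alpha|+|\alpha'|<\pi/2$. Put
\[
(\xi,\zeta)=\begin{cases}(\tan\alpha',\tan\alpha)&\text{if $m$ is even},\\ (\tan\alpha,\tan\alpha')&\text{if $m$ is odd}.\end{cases}
\]
Then $|\xi\zeta|<1$, and $\xi,\zeta$ increase along each arc on which $m$ is constant.

For even $m$ the matrix \eqref{eq:hess} maps $(1,\zeta)$ to a multiple of $(1,\xi)$. For odd $m$ it maps $(-\xi,1)$ to a multiple of $(-\zeta,1)$. In both cases $(1-\xi\zeta)\sin\phi=r\xi-\zeta/r$, where $r=|w|$. Together with $|\sin\phi|<1$ and $|\xi\zeta|<1$, this gives
\begin{equation}\label{eq:bc}
|\xi|<\frac1r,\qquad|\zeta|<r,\qquad \phi=\operatorname{gd}\big(\artanh(r\xi)-\artanh(\zeta/r)\big).
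\end{equation}
Here $\operatorname{gd}=\arcsin\circ\tanh$ is odd, increasing and $1$-Lipschitz.

\medskip
\noindent{\bf Step 2: level curves.}
Call $r\in(\lambda_0,\lambda)$ \emph{good} if it is a regular value of $|w|$ and of $|w|\big|_{\del\Omega}$, and is not attained at a discarded point. Almost every $r$ is good. The function $\log|w|$ is harmonic and non-constant, so for good $r$ the set $\{|w|=r\}$ is a finite union of disjoint smooth crosscuts.

Among the crosscuts bounding the component of $\{|w|<r\}$ that contains $x_c$, exactly one separates $x_c$ from $x_*$. Call it $\Gamma_r$, and let $I_r$ be the arc of $\del\Omega$ on the side of $x_*$. These components grow with $r$, so the arcs $I_r$ shrink. Let $I_r$ run counterclockwise from $P_1(r)$ to $P_2(r)$, and lift these nested arcs together. Subscripts $1,2$ will denote values at $P_1(r),P_2(r)$. The Cauchy-Riemann equations for $\log w=\log|w|-i\phi$ give
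\[
F(r):=\int_{\Gamma_r}\big|\nabla\log|w|\big|=\phi_1-\phi_2>0 .
\]
For an interval $(r_0,r_1)\subset(\lambda_0,\lambda)$ put $\mathcal R=\int_{r_0}^{r_1}\frac{dr}{rF(r)}$. If every $\Gamma_r$ with $r\in(r_0,r_1)$ has length at least $1$ in some conformal metric, then Cauchy-Schwarz and the coarea formula show that $\mathcal R$ is at most the area of that metric.

In the disc, let $x_*$ correspond to $z_*\in(0,1)$. Each $\Gamma_r$ meets $[0,z_*]$ and reaches the unit circle. So it has length at least $1$ in the metric $3|dz|/(|1-z|+1-z_*)$. Computing the area and using Lemma~\ref{lem:hyp}, we find that
\begin{equation}\label{eq:resistance}
\mathcal R\leq C+C\log\frac1{1-z_*}\leq CT .
\end{equation}

\medskip
\noindent{\bf Step 3: flux bounds.}
As $r$ increases, $m_1$ is non-decreasing and $m_2$ is non-increasing. Also $k=m_2-m_1$ lies in $\{0,\dots,4\}$. So $(\lambda_0,\lambda)$ splits into at most five intervals, at most one for each value of $k$, on which $m_1$ and $m_2$ are constant. Let $(r_0,r_1)$ be one of them.

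On this interval $\xi_1,\zeta_1$ are non-decreasing in $r$, and $\xi_2,\zeta_2$ are non-increasing. Applying the inequalities in \eqref{eq:bc} at good values tending to $r_0$ and to $r_1$, we get
\[
\xi_1\leq1/r_1,\qquad\xi_2\geq-1/r_1,\qquad\zeta_1\geq-r_0,\qquad\zeta_2\leq r_0 .
\]
By \eqref{eq:bc}, $F(r)\leq4(r/r_1+r_0/r)$ for good $r\in[2r_0,r_1/2]$. If $r_1\geq16r_0$, integrating over $\sqrt{r_0r_1}<r<2\sqrt{r_0r_1}$ gives $\mathcal R\geq c\sqrt{r_1/r_0}$. Hence, in all cases,
\begin{equation}\label{eq:k1}
r_1/r_0\leq C(1+\mathcal R)^2 .
\end{equation}
If $k=0$, then in addition $\xi_1\leq\xi_2$. So $F(r)\leq2\artanh(r_0/r)\leq4r_0/r$ for good $r\in[2r_0,r_1)$, and
\begin{equation}\label{eq:k0}
r_1/r_0\leq C(1+\mathcal R).
\end{equation}

Finally, suppose $k\geq2$. We claim that $\mathcal R\leq C$. If $m_1$ is even, then $a'_1\leq m_1\pi/2+1/r$ by \eqref{eq:bc}. Also $a_2'\geq m_1\pi/2+\pi-1/r$: this follows from \eqref{eq:bc} when $k=2$, and from $|\alpha'|<\pi/2$ when $k\geq3$. If $m_1$ is odd, the same holds for $a$. Thus the tangent turns by at least $\pi-2/\lambda_0$ along $I_r$ or along $\nabla u(I_r)$.

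The points $x_c$ and $\nabla u(x_c)$ are at distance at least $c$ from the respective boundaries, by Proposition~\ref{prop:caf}. So there is $c_1>0$ such that, in each domain, the outer normal makes an angle at most $\pi/2-c_1$ with the ray from that point. If $\lambda_0\geq2/c_1$, it follows that $I_r$ subtends an angle at least $c_1$ at $x_c$, or $\nabla u(I_r)$ does so at $\nabla u(x_c)$.

Every segment from $x_c$ to $I_r$ meets $\Gamma_r$, and likewise in $\Omega'$. Since $\Gamma_r$ reaches the boundary, either $\Gamma_r$ or $\nabla u(\Gamma_r)$ has Euclidean diameter at least $c$. Both $|dx|^2$ and $|dy|^2$ are bounded by the conformal metric $(\Delta u)\,G$, whose area is $\int_\Omega\Delta u\leq C$. The claim follows from Step 2.

\medskip
By \eqref{eq:resistance}, \eqref{eq:k1} and \eqref{eq:k0}, the ratio $r_1/r_0$ is at most $C$ for $k\geq2$, at most $CT^2$ for $k=1$, and at most $CT$ for $k=0$. Multiplying gives $\lambda\leq CT^3$.

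For the modulus of continuity, let $|x-z|=r\leq1$, and join $x$ to $z$ through the points $(1-r)x+rx_c$ and $(1-r)z+rx_c$. Since $d((1-\tau)p+\tau x_c)\geq\tau/K$ for $p\in\Omega$, integrating the Hessian bound along this path gives $Cr\log^3(e/r)$.

\subsection{The exponent is optimal}
For small $\eps\geq0$ take
\[
\Omega=(0,1)^2,\qquad\Omega'_\eps=\Big\{y:\ -\eps y_1<y_2<y_1<\sqrt{2/(1+\eps)}\Big\}.
\]
The triangle has area $1$. Its two edges at the origin are the \emph{diagonal} edge $\{y_2=y_1\}$ and the \emph{lower} edge $\{y_2=-\eps y_1\}$.

When $\eps=0$, the origin maps to the origin, as in Section~\ref{sec:sharp}. Near the origin, the left edge of $\Omega$ then maps into the diagonal edge, and the bottom edge maps into the lower edge. As $\eps\to0$, the transport maps converge uniformly on $\overline\Omega$, by Proposition~\ref{prop:caf} and uniqueness. By Rad\'o's theorem \cite[Theorem 2.11]{Pomm}, so do the conformal identifications with the closed disc.

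Let $\eps>0$ be small, so that $p=\nabla v(0)$ is a boundary point close to the origin. It cannot have the form $(\tau,0)$ with $\tau>0$. Otherwise $\nabla u(0)$ would lie on the open diagonal edge, and $(p-0)\cdot(\nabla u(p)-\nabla u(0))$ would be negative. So $p$ lies on the closed left edge.

Identify $\Omega$ conformally with the upper half-plane $\mathbb H$, so that $x_c$ corresponds to $i$, and $p$ and the origin correspond to $-b$ and $b$, where $b\geq0$. Then $b\to0$ as $\eps\to0$. Consider the holomorphic function
\[
W=iw=\frac{u_{12}+i}{u_{22}}:\mathbb H\to\mathbb H .
\]
For a constant $c_0>0$ independent of $\eps$, the boundary behaviour is as follows.
\begin{itemize}
\item On $(-c_0,-b)$ the left edge maps into the diagonal edge, and $\re W=1$.
\item On $(-b,b)$ the left edge maps into the lower edge, and $\re W=-1/\eps$.
\item On $(b,c_0)$ the bottom edge maps into the lower edge, and $\re W=-\eps|W|^2$.
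\end{itemize}
To justify these conditions, note that in each case the two edges have normals with positive inner product. A unimodular change of variables turns them into $\{x_2=0\}$ and $\{y_2=0\}$. Even reflection and interior regularity then show that $u$ is smooth up to each open arc. The three equations say that $D^2u$ maps one tangent direction to the other.

We use the following consequence of the Cauchy-Riemann equations, for $f$ holomorphic in $\mathbb H$ and $z_0\in\R$:
\begin{equation}\label{eq:CR}
\rho\frac d{d\rho}\int_0^\pi\im f(z_0+\rho e^{i\psi})\,d\psi=\re f(z_0+\rho)-\re f(z_0-\rho).
\end{equation}

On the first and third arcs, $W$ lies on the hyperbolic geodesics with endpoints $\{1,\infty\}$ and $\{-1/\eps,0\}$. Their distance $\mu$ satisfies $\cosh\mu=1+2\eps$, so $\mu\geq\sqrt\eps$. Choose an automorphism $M$ of $\mathbb H$ taking them to $\{|z|=1\}$ and $\{|z|=e^\mu\}$. Apply \eqref{eq:CR} to $f=\log(M\circ W)$, with $z_0=0$ and $b<\rho<c_0$. The right side equals $\mu$, while $0<\im f<\pi$. Hence $b>0$ and $\mu\log(c_0/b)\leq\pi^2$. With $T=\eps^{-1/2}$, this says that
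\[
b\geq c_0e^{-\pi^2T}.
\]

Next apply \eqref{eq:CR} to $f=W$, with $z_0=-b$ and $0<\rho\leq b$. The right side equals $-(1+T^2)$, and $\im W>0$. So at $\rho=be^{-T}$,
\[
\int_0^\pi\im W(-b+\rho e^{i\psi})\,d\psi\geq T^3 .
\]
By even reflection, $\im W$ extends to a positive harmonic function on $\{0<|z+b|<2b\}$. Harnack's inequality gives $\im W(-b+i\rho)\geq cT^3$.

Let $x\in\Omega$ correspond to $-b+i\rho$. Then $d_{\rm hyp}(x,x_c)\leq C+\log(1/\rho)\leq CT$, so $\log(e/d(x))\leq CT$ by Lemma~\ref{lem:hyp}. On the other hand,
\[
u_{11}(x)\geq\frac1{u_{22}(x)}=\im W\geq cT^3 .
\]
Since $T\to\infty$ as $\eps\to0$ while $K$ stays fixed, the exponent $3$ cannot be lowered. This completes the proof of Theorem~\ref{thm:plane}.\qed

\end{document}
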